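\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{construction}[thm]{Construction}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\coh}{\mathrm{H}}
\newcommand{\ee}{\varepsilon}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fV}{\mathfrak{V}}
\newcommand{\tX}{\widetilde{X}}

\begin{document}

\title{Perfectoid Galois towers of algebraic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which Galois towers of a $p$-adic algebraic curve, with finitely many branch points and arbitrary profinite Galois group, are perfectoid spaces. Such a tower is perfectoid if and only if it is deeply ramified at a single valuation with imperfect residue field. Otherwise it splits over a disc around every unbranched point. In particular, the tower is perfectoid as soon as one ramification index is divisible by $p^\infty$. The proof uses no Sen operator. It rests on potential theory for the different and on a weighted Cousin problem combined with Frobenius.
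\end{abstract}

\maketitle

\section*{Introduction}
Let $C$ be a complete algebraically closed extension of $\mathbb{Q}_p$, let $X$ be a connected smooth projective curve over $C$ and let $S\subset X(C)$ be finite. Let $L/C(X)$ be a Galois extension unramified outside $S$, with group $G$. Let $Y\to X$ run over the coverings defined by the finite Galois subextensions of $L$, and put $\tX=\varprojlim Y$, regarded as a functor on perfectoid spaces over $C$. We call $\tX$ \emph{perfectoid} if it is representable.

Let $x$ be a point of type $2$ of the Berkovich curve $X$ and let $K=\HH(x)$. The residue field of $K$ is imperfect, with a $p$-basis of one element. Let $L_x$ be the compositum of $L$ and $K$ in an algebraic closure $\overline{K}$, and let $C_x$ be the completion of $\overline{K}$. Denote by $\delta_Y(x)$ the valuation of the different of $Y/X$ at $x$.

Sen's theory for imperfect residue fields (\cite{Bri}, \cite{Ohk}) and Hyodo's calculation of Galois cohomology (\cite{Hyo}) begin with descent to a Kummer tower, which works because that tower is perfectoid. One would like to know which other towers have this property. For local fields, the answer is due to Sen \cite{Sen} in the Lie case and to Coates and Greenberg \cite{CG} in general. For varieties, the problem is posed by Bellovin, Cai and Howe \cite[Question~1.1]{BCH}, who solve it for abelian varieties. Modular curves of infinite level \cite{Sch2} and universal coverings of curves of positive genus \cite{BGH} are known to be perfectoid. When $G$ is a $p$-adic Lie group, Rodr\'iguez Camargo conjectured that perfectoidness is equivalent to the surjectivity of the geometric Sen map \cite[Conjecture~3.3.5]{RC}. Tongmu He \cite{He} deduced from surjectivity that the residue fields are perfectoid. Qiu and Yu \cite{QY} showed that surjectivity is not necessary, but that it holds generically on a curve if the tower is perfectoid in the pro-\'etale site.

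We answer the question for Galois towers of algebraic curves, with no hypothesis on $G$. The whole tower is governed by the single field $L_x$.

\begin{thm}[Main Theorem]\label{thm:main}
The following are equivalent.
\begin{enumerate}
\item $\tX$ is perfectoid.
\item The completion of $L_x$ is a perfectoid field.
\item $\coh^1_{\mathrm{cont}}(\mathrm{Gal}(\overline{K}/L_x),C_x)=0$.
\item The numbers $\delta_Y(x)$ are unbounded.
\item There is no open disc in $X$ over which every $Y$ splits.
\end{enumerate}
If they hold, the inverse image in $\tX$ of every affinoid of $X$ is affinoid perfectoid. If they fail, every point of $X(C)\setminus S$ lies in an open disc over which every $Y$ splits.
\end{thm}

\begin{cor}\label{cor:main}
$\tX$ is perfectoid in each of the following cases.
\begin{enumerate}
\item The ramification indices over some point of $S$ are divisible by arbitrarily large powers of $p$.
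\item $S=\emptyset$ and the images of $\coh^2(G,\mathbb{Z}/p^n)\to\coh^2_{\textup{\'et}}(X,\mathbb{Z}/p^n)$, $n\ge 1$, have unbounded order.
\item $G$ is a $p$-adic Lie group and the geometric Sen map over $X\setminus S$ is not identically zero.
\end{enumerate}
\end{cor}

Conditions (i) and (ii) are purely topological: they involve neither the moduli nor the reduction of $X$. They apply to iterated monodromy groups and to products of finite simple groups, where there is no Sen operator (Remark~\ref{rem:ex}). The theorem fails without the Galois hypothesis or the finiteness of $S$ (Remark~\ref{rem:sharp}). We do not treat higher dimensions, nor perfectoidness in the pro-\'etale site, which is strictly stronger than representability (see \cite{BCH}).

The main implication is (iv)$\Rightarrow$(i). In $\S\ref{sec:dif}$ we express the differents by subharmonic functions of bounded mass. In $\S\ref{sec:pot}$ we study a limit of these functions, which a priori may have a dense set of poles. In $\S\ref{sec:cal}$ we use this limit as a weight to prove a vanishing theorem. The theorem is deduced in $\S\ref{sec:pro}$ and the corollary in $\S\ref{sec:app}$.

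\section*{Notation and convention}
We normalize $|p|=p^{-1}$, and $\log$ has base $p$. A curve is connected, smooth and projective over $C$, and is identified with its Berkovich space. An affinoid $V$ in a curve is a strictly affinoid domain. Its boundary is a finite set of points of type $2$. It is compact, locally connected and of topological dimension $1$, and it has a basis of open sets whose boundaries are finite and of type $2$ (\cite{Ber}, \cite{BPR}).

A skeleton is the skeleton $\Gamma_{\fY}$ of a semistable model $\fY$. Its complement is a disjoint union of open discs, each with one boundary point, and collapsing them defines a continuous retraction. A skeleton can be enlarged to contain any finite set of points of type $2$. In genus $\ge2$, the skeleton of the stable model consists of the points having no disc as a neighborhood \cite[Theorem~4.22]{BPR}.

Let $\Hyp$ be the set of points not of type $1$, with its path metric $d$. A finite Galois covering $f:Y\to X$ is a topological quotient by its group, and paths lift along it. On paths, $f$ is piecewise linear, and it multiplies lengths by the local degree $n_y=[\HH(y):\HH(f(y))]$ (\cite[\S3]{CTT}). If $Q$ is a non-zero rational function, $\log|Q|$ is $\deg Q$-Lipschitz on $\Hyp$. If $Q$ has no pole in an open disc $D$ with boundary point $a$, then for $z\in D$ we have Jensen's formula
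\begin{equation}\label{eq:jensen}
\log|Q(a)|-\log|Q(z)|=\sum_{\zeta\in D(C)}\mathrm{ord}_\zeta(Q)\cdot\mathrm{length}([a,z]\cap[a,\zeta]).
\end{equation}

\section{General lemmas on curves}\label{sec:gen}
Let $y$ be a point of type $2$ of a curve $Y$. A \emph{parameter} at $y$ is a rational function $t$ with $|t(y)|=1$ whose residue is a $p$-basis of the residue field of $\HH(y)$. The K\"ahler norm of a $1$-form at $y$ is $\|h\,dt\|_y=|h(y)|$. It does not depend on $t$, and $\|dh\|_y\le|h(y)|$. For a semistable model $\fY$, let $|\cdot|_{\fY}$ be the continuous metric defined by the dualizing sheaf $\omega_{\fY}$.

\begin{lem}[{cf. \cite[\S\S2.3--2.4]{CTT}}]\label{lem:norm}
${ }$
\begin{enumerate}
\item $\log\|\omega\|_y=\log|\omega|_{\fY}(y)-d(y,\Gamma_{\fY})$.
\item Let $f:Y\to X$ be finite, $x=f(y)$, and let $\delta$ be the valuation of the different of $\HH(y)/\HH(x)$. Then $\|f^*\omega\|_y=p^{-\delta}\|\omega\|_x$, and the trace maps the unit ball of $\HH(y)$ onto the ball of radius $p^{-\delta}$ of $\HH(x)$. In particular, $0\le\delta\le v_p(n_y)$.
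\end{enumerate}
\end{lem}
\begin{proof}
(i) This is clear at a vertex. On a residue disc or annulus with coordinate $T$, the form $dT$, resp. $dT/T$, has $|\cdot|_{\fY}=1$, while $\|dT\|_y$ is the radius of $y$.

(ii) The formula for norms is in \cite[\S2.4]{CTT}. The extension is defectless, has ramification index $1$ and has a simple residue extension. Hence the extension of valuation rings is finite free and monogenic, and the classical description of the trace by the different applies. The last assertion follows from $\mathrm{Tr}(1)=n_y$.
\end{proof}

\begin{lem}\label{lem:root}
Let $y\in Y$ be a point not of type $1$ and let $F\in C(Y)^\times$. Assume $\|dF/F\|\le|p|$ at all points of type $2$ in a neighborhood of $y$. Then $|h^p-F|\le|pF|$ for some $h\in\HH(y)$.
\end{lem}
\begin{proof}
Let $y$ be of type $2$, with parameter $t$. We may assume $|F(y)|=1$. The ring $\OO_{\HH(y)}/p$ is ind-\'etale over $(\OO_C/p)[t]$, so it is free over its subring of $p$-th powers with basis $1,t,\dots,t^{p-1}$. Since $dF/dt=0$ in this ring, $F$ is a $p$-th power in it.

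If $y$ is of type $3$, resp. $4$, expand $F=\sum a_nT^n$ on a small closed annulus, resp. disc, around $y$ containing no zero or pole of $F$. At $y$, resp. at the boundary point of the disc, the hypothesis gives $|na_nT^n|\le|pF|$ for all $n$. Take $h=\sum a_{pn}^{1/p}T^n$.
\end{proof}

The next lemma is a vanishing theorem of Grauert--Riemenschneider type. The weight is handled by the usual cyclic covering trick.

\begin{lem}\label{lem:cousin}
Let $V=W_1\cup W_2$ be an open covering of an affinoid in $Y$. Let $P\in C(Y)^\times$ have no pole on $V$ and no zero on $W_1\cap W_2$, and put $u=\frac1\ell\log|P|$, where $\ell\ge1$ is prime to $p$. Let $\omega$ be a holomorphic $1$-form on $W_1\cap W_2$ with $\log\|\omega\|\le u$ at the points of type $2$. Then $\omega=\omega_1-\omega_2$, where $\omega_i$ is holomorphic on $W_i$ and satisfies the same inequality.
\end{lem}
\begin{proof}
First let $P=1$. Choose compact strictly analytic domains $V_i\subset W_i$ covering $V$. Choose a semistable model $\fY$ in which they come from formal opens $\fV_i$, and such that $\fV=\fV_1\cup\fV_2$ misses a component of the special fiber. Let $E$ be a section through a smooth point of that component.

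By duality, $\coh^1$ of $\omega_{\fY}(E)$ vanishes on the special fiber. Hence it vanishes on $\fY/p$, by Nakayama's lemma. On a noetherian space of dimension $1$, restriction to an open subset is surjective on $\coh^1$. So $\coh^1(\fV,\omega_{\fY}/p)=0$, and $\coh^1(\fV,\omega_{\fY})=0$ by successive approximation. The form $\omega$ has norm $\le1$ at the vertices and the special fiber is reduced, so $\omega$ is a section of $\omega_{\fY}$ on $\fV_1\cap\fV_2$. Thus $\omega=\omega_1-\omega_2$ with $\omega_i\in\omega_{\fY}(\fV_i)$, and $\|\omega_i\|\le1$ by Lemma~\ref{lem:norm}(i). Extend $\omega_1$ to $W_1\cap V_2$ by $\omega+\omega_2$, and extend $\omega_2$ similarly.

In general, pass to the cyclic covering defined by $P^{1/\ell}$, which preserves K\"ahler norms by Lemma~\ref{lem:norm}(ii). Apply the first case to $\omega/P^{1/\ell}$, multiply by $P^{1/\ell}$ and average over the Galois group.
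\end{proof}

Let $\mathcal F$ be an abelian sheaf on an affinoid $V$. For an open neighborhood $W$ of $x\in V$ and $g\in\mathcal F(W\setminus\{x\})$, denote by $[x,g]\in\coh^1(V,\mathcal F)$ the \v{C}ech class of $g$ for the covering $\{W,V\setminus\{x\}\}$. It does not change when $W$ is shrunk.

\begin{lem}\label{lem:cut}
Let $\Sigma\subset V$ be closed, possibly equal to $V$. Assume that each component of $V\setminus\Sigma$ has exactly one boundary point, which is of type $2$. Let $\rho:V\to\Sigma$ be the retraction collapsing each component to that point.
\begin{enumerate}
\item $\rho$ is continuous.
\item A class in $\coh^1(V,\mathcal F)$ which vanishes on $V\setminus\Sigma$ is a finite sum of classes $[x,g]$ with $x\in\Sigma$ of type $2$.
\end{enumerate}
\end{lem}
\begin{proof}
A connected set $U$ meeting $\Sigma$ satisfies $\rho(U)\subset U$. This gives (i).

For (ii), cover $\Sigma$ by finitely many opens $U_\alpha$ on which the class vanishes and whose boundaries are finite and of type $2$. Let $Z$ be the image under $\rho$ of the union of these boundaries. A component of $V\setminus Z$ which meets $\Sigma$ avoids all the boundaries, so it lies in some $U_\alpha$. The other components lie in $V\setminus\Sigma$. Hence the class vanishes on $V\setminus Z$. It also vanishes on a disjoint union of small neighborhoods of the points of $Z$. Now apply the Mayer--Vietoris sequence.
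\end{proof}

\section{Differents in a Galois tower}\label{sec:dif}
In $\S\S\ref{sec:dif}$--$\ref{sec:cal}$, we assume that $X$ has genus $g_X\ge2$. The study of the different as a function on a curve goes back to Gabber and L\"utkebohmert \cite{Lut}; see also \cite{CTT}.

Let $f:Y\to X$ be a member of the tower, $\fY$ its stable model and $\Gamma_Y$ the skeleton of $\fY$. The quotient of an open disc by a finite group is an open disc, so $f^{-1}(\Gamma_X)\subset\Gamma_Y$. For $z\in\Hyp\subset X$, put $\kappa_Y(z)=d(y,\Gamma_Y)$, where $y$ is any point over $z$. Then $0\le\kappa_Y\le\kappa_X$.

\begin{construction}
Choose a point $\infty\in X(C)\setminus S$ and a non-zero rational vector field $\partial$ on $X$ which is regular outside $\infty$ and vanishes on $S$. Let $M$ be the order of its pole. The lift of $\partial$ to $Y$ is regular outside $f^{-1}(\infty)$, where its poles have order $M$. The function $\log|\partial|_{\fY}$ is Galois invariant, so it defines a continuous function
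\[
\psi_Y:X\setminus\{\infty\}\to[-\infty,+\infty).
\]
By Lemma~\ref{lem:norm}, at the points of type $2$ we have
\begin{equation}\label{eq:basic}
\log\|\omega\|=\log|\langle\omega,\partial\rangle|-\psi_Y-\kappa_Y\ \text{ for a form $\omega$ on $Y$},\qquad
\delta_Y=\psi_Y+\kappa_Y-\psi_X-\kappa_X.
\end{equation}
\end{construction}

We call a function \emph{elementary} if it equals $\frac1n\log|Q|$, where $Q\in C(X)^\times$ is regular outside $\infty$ and $\deg Q\le Mn$.

\begin{lem}\label{lem:psi}
On any finite subset of $X\setminus\{\infty\}$, $\psi_Y$ agrees with an elementary function. Hence $\psi_Y$ is $M$-Lipschitz on $\Hyp$, and on an open disc not containing $\infty$ it is at most its value at the boundary point.
\end{lem}
\begin{proof}
The sheaf $\omega_{\fY}^{\otimes3}$ is globally generated. Choose a section $s$ which generates it at the reductions of all points over the given set. Take $Q=\mathrm{N}_{Y/X}\langle s,\partial^{\otimes3}\rangle$ and $n=3\deg f$.
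\end{proof}

\begin{cor}\label{cor:harnack}
For points $x,x'$ of type $2$ and every $Y$, we have
\[
|\delta_Y(x)-\delta_Y(x')|\le2Md(x,x')+\kappa_X(x)+\kappa_X(x').
\]
\end{cor}
\begin{proof}
Combine (\ref{eq:basic}) with Lemma~\ref{lem:psi}.
\end{proof}

\begin{dfn}
The tower is \emph{deep} if $\delta_Y(x)$ is unbounded for one, hence every, point $x$ of type $2$. Since $\delta_Y(x)$ increases with $Y$, it then tends to $+\infty$.
\end{dfn}

\begin{lem}\label{lem:deep}
Assume that the tower is deep.
\begin{enumerate}
\item $\kappa_Y\to0$ uniformly on every skeleton $\Gamma$ of $X$.
\item Let $q$ be a power of $p$, let $z\in X$, and let $F_y\in\HH(y)$ be given for each $y\in Y$ over $z$. Then there is $Y'\to Y$ in the tower such that, for every $y'\in Y'$ over such a point $y$, some $h\in\HH(y')$ satisfies $|h^q-F_y|\le|pF_y|$.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By Corollary~\ref{cor:harnack} and Lemma~\ref{lem:norm}(ii), the local degrees over the points of type $2$ of $\Gamma$ tend uniformly to $+\infty$. Join a point of $\Gamma$ to $\Gamma_X$ by an arc in $\Gamma$. A lift of this arc ends on $\Gamma_Y$, and its length tends uniformly to $0$.

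(ii) By iteration we may assume $q=p$. We may also assume that $z\in\Hyp$ and, by density, that $F_y=F\in C(Y)^\times$. By (\ref{eq:basic}) and Lemma~\ref{lem:psi}, $\psi_{Y'}(z)\to+\infty$. On $Y'$ we have $\log\|dF/F\|\le\log|\partial F/F|-\psi_{Y'}$. For large $Y'$, the right side is $<-1$ at the points over $z$, hence near them. Apply Lemma~\ref{lem:root}.
\end{proof}

\begin{lem}\label{lem:shallow}
Assume that the tower is not deep.
\begin{enumerate}
\item The $\psi_Y$ are uniformly bounded above on every affinoid $V$ not containing $\infty$.
\item Every $z\in X(C)\setminus S$ lies in an open disc over which every $Y$ splits.
\end{enumerate}
\end{lem}
\begin{proof}
(i) By (\ref{eq:basic}) and Lemma~\ref{lem:psi}, they are uniformly bounded on a skeleton containing the boundary of $V$, and their maxima on $V$ are attained there.

(ii) Choose $\infty\ne z$ and $\partial$ with $\partial(z)\ne0$. Let $y\in Y$ lie over $z$. The component of $Y\setminus\Gamma_Y$ containing $y$ maps into the component of $X\setminus\Gamma_X$ containing $z$. In coordinates on these unit discs centered at $y$ and $z$, the map is $t=\sum_{n\ge1}a_nT^n$ with $|a_n|\le1$. Here $\log|a_1|=\psi_X(z)-\psi_Y(z)\ge-c$, with $c$ independent of $Y$ by (i). The inverse series converges for $|t|<|a_1|^2$. So the Galois covering $Y$ has a section over $|t|<p^{-2c}$.
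\end{proof}

\section{The limit potential}\label{sec:pot}
Fix an affinoid $V\subset X$, choose $\infty\notin V$, and let $\Gamma_0$ be a skeleton of $X$ containing the boundary of $V$. Each component of $X\setminus\Gamma_0$ is contained in $V$ or disjoint from it.

\begin{construction}\label{con:psi}
Choose $N_Y\in\mathbb{Z}$ with $-1\le\max_V\psi_Y-N_Y\le0$. By Lemma~\ref{lem:psi}, the net $(\psi_Y-N_Y)_Y$ is pointwise bounded on $\Hyp$. Let $\psi:\Hyp\to\mathbb{R}$ be a cluster point for pointwise convergence. It is $M$-Lipschitz, it is $\le0$ on $V\cap\Hyp$, and it is a pointwise limit of elementary functions. By equicontinuity, for every skeleton $\Gamma$ and $\ee>0$ there are arbitrarily large $Y$ with $|\psi_Y-N_Y-\psi|<\ee$ on $\Gamma$.
\end{construction}

We do not know that $\psi$ is continuous for the Berkovich topology. The following substitute is modeled on Cartan's quasi-continuity theorem in classical potential theory.

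\begin{prop}\label{prop:barrier}
Let $x\in V$ be of type $2$ and let $\ee,\beta>0$. There is a skeleton $\Gamma\supset\Gamma_0\cup\{x\}$, with retraction $\tau$, having the following property. Call $z\in V\cap\Hyp$ \emph{bad} if
\[
\psi(\tau z)>\max(\psi(z),-\beta)+3\ee.
\]
Then for every $r>0$ there is a function $u=\frac1\ell\log|P|$, with $\ell$ prime to $p$ and $P\in C(X)^\times$ regular outside $\infty$, such that
\[
u(x)=0,\qquad u\le\ee\ \text{ on }V,\qquad u(z)\le-\beta\ \text{ for all bad $z$ with }d(z,\tau z)\le r.
\]
\end{prop}
\begin{proof}
We may assume $x\in\Gamma_0$. Put $A=2(\beta+\ee)/\ee$ and choose $\nu>0$ with $2A\nu\cdot\mathrm{diam}(\Gamma_0)\le\ee$. By Tychonoff's theorem, there is a net of elementary functions $\frac1n\log|Q|$ converging to $\psi$ along which
\[
\mu(U)=\lim\tfrac1n\#\{\text{zeros of $Q$ in $U$, with multiplicity}\}
\]
exists for every $U\subset X$. Then $\mu$ is finitely additive and $\mu(X)\le M$. For an open disc $D\subset V\setminus\Gamma_0$ with boundary point $a$ and for $z\in D\cap\Hyp$, (\ref{eq:jensen}) gives
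\begin{equation}\label{eq:mass}
0\le\psi(a)-\psi(z)\le\mu(D)\,d(a,z).
\end{equation}

For $j\ge1$, let $\mathcal D_j$ be the set of open discs $D\subset V\setminus\Gamma_0$, of any real radius, such that $\psi=-j\ee$ at the boundary point and $\psi<-j\ee$ on $D\cap\Hyp$. The members of $\mathcal D_j$ are pairwise disjoint, so their masses have sum $\le M$. Put $J=\lceil\beta/\ee\rceil$. Choose a skeleton $\Gamma\supset\Gamma_0$ meeting enough of these discs that
\[
\sum_{j\le J}\ \sum_{D\in\mathcal D_j,\ D\cap\Gamma=\emptyset}\mu(D)<\nu.
\]

Let $z$ be bad with $d(z,\tau z)\le r$, and let $j$ be the least integer with $-j\ee<\psi(\tau z)$. Then $1\le j\le J$ and $\psi(z)<-(j+2)\ee$. Let $a$, resp. $a'$, be the last point of $[\tau z,z]$ where $\psi=-j\ee$, resp. $-(j+1)\ee$. Let $D\supset D'$ be the open discs containing $z$ with boundary points $a,a'$. By (\ref{eq:mass}), we have $D\in\mathcal D_j$, $D'\in\mathcal D_{j+1}$ and $\mu(D')\ge\ee/r$. Moreover $D\cap\Gamma=\emptyset$. Since $j$ and $D'$ determine $D$, only finitely many triples $(j,D,D')$ occur as $z$ varies.

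Hence some member $(Q,n)$ of the net has the following two properties: $\log|Q(a)|-\log|Q(a')|\ge n\ee/2$ for all these triples, and the part $E$ of the divisor of $Q$ lying in the union of the discs $D$ has degree $<n\nu$.

Let $\ell$ be large and prime to $p$, and put $k=\lceil A\ell/n\rceil$. By Riemann--Roch, there is $P\ne0$, regular outside $\infty$ and vanishing on $kE$, with $\deg P\le k\deg E+g_X\le2A\nu\ell$. Scale it so that $|P(x)|=1$. Then $u=\frac1\ell\log|P|$ is $2A\nu$-Lipschitz. So $u\le\ee$ on $\Gamma_0$, and hence on $V$. For $z$ as above, (\ref{eq:jensen}) gives
\[
u(z)\le u(a')\le u(a)-\frac{k}{\ell}\cdot\frac{n\ee}{2}\le\ee-\frac{A\ee}{2}=-\beta.\qedhere
\]
\end{proof}

\section{Calculation of cohomology}\label{sec:cal}
Keep $V$ and $\psi$ as in $\S\ref{sec:pot}$. Put $V_Y=f^{-1}(V)$, $\A_Y=f_*\OO_{V_Y}$ and $\A=\varinjlim\A_Y$. These are sheaves for the Berkovich topology of $V$. For a local section $F$, the function $|F|(z)=\max_{y\mapsto z}|F(y)|$ is continuous. For a continuous function $w:V\to\mathbb{R}$, let $\A_Y(w)$ and $\A(w)$ be the subsheaves defined by $\log|F|<w$. This section is devoted to the following vanishing theorem.

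\begin{thm}\label{thm:van}
If the tower is deep, then $\coh^1(V,\A(0)/p)=0$.
\end{thm}

Assume that the tower is deep and put $H=\coh^1(V,\A(0))$. For $x\in V$ of type $2$ and $a\le0$, let $H(x,a)\subset H$ consist of the classes $[x,g]$ with $g$ a section of some $\A_Y(a)$. Note that $H(x,a)\subset pH$ for $a\le-1$. For a power $q$ of $p$ and a rational number $m\ge1$, put
\[
H_{q,m}=pH+\sum_xH\Bigl(x,\frac{\psi(x)-m}{q}\Bigr).
\]

\begin{prop}\label{prop:step}
$H_{q,m}\subset H_{q,m+1/2}$.
\end{prop}

We solve the Cousin problem for the $q$-th power of a cocycle and then extract $q$-th roots. This use of Frobenius to divide an error is borrowed from the proofs of almost purity (cf. \cite{Sch1}). The main point is to control where the remaining error is supported.

\begin{proof}
Let $c=[x,g]$, where $g$ is defined on $W\setminus\{x\}$ and $q\log|g|<\psi(x)-m$. Put $\ee=1/20$ and $\beta=q+2$, and take $\Gamma,\tau$ from Proposition~\ref{prop:barrier}.

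\emph{Step 1: Choice of a level.} By Construction~\ref{con:psi} and Lemma~\ref{lem:deep}(i), we can choose $Y$ such that $g$ is a section of $\A_Y$, and such that $|\psi_Y-N_Y-\psi|<\ee$ and $\kappa_Y<\ee$ on $\Gamma$. Put $\phi=\psi\circ\tau-m$. This is a continuous function on $V$ with $\phi\le-1$. By Lemma~\ref{lem:psi}, $\psi_Y-N_Y-m<\phi+\ee$ on $V$.

Let $\Sigma=\{z\in V\cap\Hyp\mid\kappa_Y(z)\le2\}$. In each component of $Y\setminus\Gamma_Y$, viewed as a unit disc, consider the open discs of radius $p^{-2}$. They avoid $f^{-1}(\Gamma)$, and $f^{-1}(V\setminus\Sigma)$ is the disjoint union of those which meet $V_Y$. Hence $\Sigma$ satisfies the hypothesis of Lemma~\ref{lem:cut}; let $\rho$ be its retraction. The set $\Sigma$ contains $x$, and its points of type $2$ are dense in it. Since $f$ is Lipschitz, $d(z,\tau z)$ has an upper bound $r$ on $\Sigma$. Let $u$ be the function given by Proposition~\ref{prop:barrier} for this $r$.

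\emph{Step 2: The Cousin problem.} Shrink $W$ so that $u>-\ee$ and $\psi_Y-N_Y>\psi(x)-\ee$ on $W$. In particular $\partial$ has no zero over $W$. Put $W_1=W$ and $W_2=V\setminus\{x\}$. Let $\omega$ be the form over $W_1\cap W_2$ with $\langle\omega,\partial\rangle=g^q$. By (\ref{eq:basic}),
\[
\log\|\omega\|\le q\log|g|-\psi_Y<u+2\ee-m-N_Y.
\]
Apply Lemma~\ref{lem:cousin} on $V_Y$, absorbing the rational constant into $P$, and contract with $\partial$. We obtain $g^q=F_1-F_2$ with $F_i\in\A_Y(W_i)$ and
\begin{equation}\label{eq:F1}
\log|F_i|\le\phi+\kappa_Y+u+3\ee\quad\text{at the points of type $2$ of }W_i.
\end{equation}

The graph $\Gamma'=\Gamma_Y\cup f^{-1}(\Gamma)$ is connected, and $\kappa_Y<\ee$ on it. The components of $V_Y\setminus\Gamma'$ are open discs on which $F_2$ is holomorphic and $\phi$ is constant. Use (\ref{eq:F1}) on $\Gamma'$ and near the boundary points of these discs, and then the maximum principle. This gives the first of the following inequalities, and the second is immediate from (\ref{eq:F1}):
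\begin{equation}\label{eq:F2}
\log|F_2|\le\phi+5\ee\ \text{ on }W_2,\qquad\log|F_2|\le\phi+u+2+3\ee\ \text{ on }\Sigma\cap W_2.
\end{equation}
By (\ref{eq:F1}), both also hold for $F_1$ at $x$.

\emph{Step 3: Extraction of roots.} Define a continuous real function on $V$ by
\[
b=\Bigl(\max\bigl(\phi+\min(-1,u+2),\,-\beta\bigr)+6\ee\Bigr)\circ\rho.
\]
Note that $b<-1$. Let $U\subset W_i$ be open and let $h\in\A_{Y'}(U)$ for some $Y'\to Y$. Call $(U,i,h)$ \emph{admissible} if
\[
\log|h^q-F_i|<b\quad\text{and}\quad\log|pF_i|<b\quad\text{on }U.
\]
In this case $|h|<1$.

Let $z\in\Sigma$, and put $i=1$ if $z=x$ and $i=2$ otherwise. By (\ref{eq:F2}), $\log|pF_i|(z)<b(z)$. So Lemma~\ref{lem:deep}(ii), approximation and continuity give an admissible triple with $z\in U$.

Next let $D$ be a component of $V\setminus\Sigma$, with boundary point $a$. Then $a\ne x$, and on $D$ we have $b=b(a)$ and $\phi=\phi(a)$. We claim that $(D,2,h)$ is admissible for some locally constant function $h$ on $f^{-1}(D)$.
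\begin{itemize}
\item If $u(a)+2\le-1$, then $\log|F_2|\le\log|F_2|(a)<b$ on $D$, by the maximum principle and (\ref{eq:F2}). Take $h=0$.
\item Otherwise $b\ge\phi-1+6\ee$ on $D$, so $\log|pF_2|<b$. A component $D'$ of $f^{-1}(D)$ is a disc of relative radius $<p^{\ee-2}$ in a component of $V_Y\setminus\Gamma'$. Choose $y\in D'(C)$. By (\ref{eq:F2}) and the Schwarz lemma, $\log|F_2-F_2(y)|\le\phi+6\ee-2<b$ on $D'$. Take $h=F_2(y)^{1/q}$ on $D'$.
\end{itemize}

Since $\Sigma$ is compact, $V$ is covered by finitely many admissible triples $(U_\alpha,i_\alpha,h_\alpha)$ of a common level $Y'$, where one of the $U_\alpha$ is $V\setminus\Sigma$.

\emph{Step 4: The new cocycle.} Put $g_{12}=-g_{21}=g$ and $g_{11}=g_{22}=0$. Then $c$ is represented by the cocycle
\[
e_{\alpha\gamma}=g_{i_\alpha i_\gamma}-h_\alpha+h_\gamma.
\]
The difference between $e_{\alpha\gamma}^q$ and $(F_{i_\alpha}-h_\alpha^q)-(F_{i_\gamma}-h_\gamma^q)$ is $p$ times a form of degree $q$ in $g_{i_\alpha i_\gamma},h_\alpha,h_\gamma$ with integer coefficients. Admissibility therefore gives $q\log|e_{\alpha\gamma}|<b$. Thus $c$ comes from a class in $\coh^1(V,\A_{Y'}(b/q))$ which vanishes on $V\setminus\Sigma$. By Lemma~\ref{lem:cut} and the continuity of $b$, the class $c$ lies in a sum of groups $H(z,(b(z)+\ee)/q)$ with $z\in\Sigma$ of type $2$.

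If $z$ is bad, then $u(z)\le-q-2$, so $b(z)+\ee\le-q$. If $z$ is not bad, then
\[
b(z)+\ee\le\max(\psi(z)-m-1,-\beta)+10\ee\le\max\bigl(\psi(z)-m-\tfrac12,\,-q\bigr).
\]
In both cases the group lies in $H_{q,m+1/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:van}]
Since $\coh^2(V,-)=0$, it suffices to prove $H=pH$. As $V$ is compact, a class $c\in H$ comes from $\A_Y(-a)$ for some $Y$ and $a>0$. By Lemma~\ref{lem:cut}, it lies in a finite sum of groups $H(x,-a)$. Hence $c\in H_{q,1}$ for large $q$. Applying Proposition~\ref{prop:step} repeatedly, we get $c\in H_{q,q}$. This group is $pH$, because $\psi\le0$.
\end{proof}

\section{Proof of main theorem}\label{sec:Pro}\label{sec:pro}
Now the genus of $X$ is arbitrary. We use the following reduction.

\begin{rem}\label{rem:genus}
Choose a cyclic covering $X'\to X$ of degree prime to $p$ and of genus $\ge2$. It can be taken unramified over any given point. Put $L'=L\cdot C(X')$. By Lemma~\ref{lem:norm}(ii) and transitivity, the towers $L/C(X)$ and $L'/C(X')$ have the same differents at corresponding points of type $2$. Hence deepness is independent of the point in every genus, and Lemma~\ref{lem:shallow}(ii) holds in every genus.
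\end{rem}

For an affinoid $V\subset X$, define $\A$ as in $\S\ref{sec:cal}$ and put
\[
R=\varprojlim_n\coh^0(V,\A/\A(-n)).
\]
For $\tilde z=(y)_Y\in\varprojlim|V_Y|$, let $\HH(\tilde z)$ be the completion of $\varinjlim\HH(y)$. An element $\sigma\in R$ is a family of values $\sigma(\tilde z)\in\HH(\tilde z)$ which, to any given precision, is locally on $V$ approximated by sections of $\A$. The supremum norm is power-multiplicative and makes $R$ a Banach $C$-algebra.

\begin{lem}\label{lem:R}
If the tower is deep, then $R$ is a perfectoid $C$-algebra.
\end{lem}
\begin{proof}
First let $g_X\ge2$. Let $\sigma\in R$ have norm $<1$. By Lemma~\ref{lem:deep}(ii), locally on $V$ there are sections $h$ of $\A(0)$ with $|h^p-\sigma|<|p|$. They are unique modulo $\A(-1/p)$, so they define a global section of $\A/\A(-1/p)$. For rational $a$ we have $\A(a)/\A(a-1)\cong\A(0)/p$. By Theorem~\ref{thm:van}, this section therefore lifts successively to an element $h\in R$, and $h^p\equiv\sigma\bmod pR^\circ$. Applying this to $p^{1/2}\sigma$ for $\sigma\in R^\circ$, we see that Frobenius is surjective on $R^\circ/p^{1/2}$. So $R$ is perfectoid.

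In general, let $R'$ be the algebra attached to $L'$ and to the inverse image of $V$ in $X'$. Then $R$ is the ring of invariants of $R'$ under $\mathrm{Gal}(L'/L)$. This group has order prime to $p$, so the Frobenius isomorphism $R'^\circ/p^{1/p}\cong R'^\circ/p$ passes to the invariants.
\end{proof}

\begin{lem}\label{lem:rep}
Assume that $R$ is perfectoid. Let $R^+$ be the smallest open integrally closed subring of $R$ containing $\OO(V)^\circ$. Then $\mathrm{Spa}(R,R^+)$ represents $\varprojlim V_Y$.
\end{lem}
\begin{proof}
Since $\OO(V_Y)^\circ$ is integral over $\OO(V)^\circ$, it suffices to show that the restriction map on continuous homomorphisms
\[
\mathrm{Hom}(R,B)\to\varprojlim\mathrm{Hom}(\OO(V_Y),B)
\]
is bijective for every perfectoid $C$-algebra $B$.

Take an element of the right side. It attaches to each point $\xi$ of the Berkovich spectrum of $B$ a point $\tilde z$ and an embedding $\HH(\tilde z)\to\HH(\xi)$. Let $\sigma\in R$. Its local approximations to precision $p^{-n}$ pull back to local functions on $\mathrm{Spa}(B,B^\circ)$ whose differences lie in $p^n\OO^+$. On an affinoid perfectoid space, $\coh^1(\OO^+)$ is almost zero \cite[Theorem~6.3]{Sch1}. So some element of $B$ is within $p^{1-n}$ of all these functions. Since $B$ is uniform, letting $n\to\infty$ gives a unique $\sigma_B\in B$ whose value at each $\xi$ is the image of $\sigma(\tilde z)$.

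The homomorphisms $\sigma\mapsto\sigma_B$ form a right inverse of the restriction map, functorial in $B$. For $B=R$ with the tautological maps, evaluation at the points $\tilde z$ shows that $\sigma_R=\sigma$. By functoriality, our right inverse is also a left inverse.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Lemmas~\ref{lem:R} and~\ref{lem:rep} give (iv)$\Rightarrow$(i), together with the assertion on affinoids. The differents vanish on a disc over which every $Y$ splits, so (iv)$\Rightarrow$(v). Lemma~\ref{lem:shallow}(ii) and Remark~\ref{rem:genus} give the converse and the last assertion.

(i)$\Rightarrow$(ii). The subfunctor of $\tX$ supported at a rank one point over $x$ is $\mathrm{Spd}\,\widehat{L_x}$. If $\tX$ is perfectoid, this subfunctor is represented by a perfectoid field. Comparing global functions by the Ax--Sen--Tate theorem, we find that this field is $\widehat{L_x}$.

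(ii)$\Rightarrow$(iii). This is almost purity for perfectoid fields.

(iii)$\Rightarrow$(iv). We use Tate's normalized traces \cite{Tate}, as is done in \cite{Hyo} and \cite{He}. Suppose $\delta_Y(x)\le c$ for all $Y$. Let $t$ be a parameter at $x$, put $K_n=K(t^{1/p^n})$ and $K_\infty=\bigcup K_n$, and let $s:\mathrm{Gal}(\overline{K}/L_x)\to\mathbb{Z}_p$ be the Kummer character of $t$. The different of $K_n/K$ has valuation $n$. So $L_x\cap K_\infty$ is finite over $K$, and $s\ne0$.

Let $E=\HH(y)\subset L_x$ contain $L_x\cap K_\infty$. The degree of $EK_n/E$ divides $p^n$, and its different has valuation $\ge n-c$. By Lemma~\ref{lem:norm}(ii), its normalized trace has norm $\le p^c$. These traces define a continuous Galois invariant $C$-linear map $\theta:\widehat{L_xK_\infty}\to\widehat{L_x}$ with $\theta(1)=1$. By (iii), there is $a\in C_x$ with $s(\gamma)=\gamma a-a$ for all $\gamma$. Then $a\in\widehat{L_xK_\infty}$ by the Ax--Sen--Tate theorem. Applying $\theta$ gives $s=0$, a contradiction.
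\end{proof}

\begin{rem}\label{rem:sharp}
Both hypotheses on $L$ are needed.
\begin{enumerate}
\item The modular tower of level $\Gamma_0(p^\infty)$ is not Galois. It is perfectoid on the anticanonical locus \cite{Sch2}, while the canonical subgroups lift the ordinary locus to it.
\item Choose integers $m_n\ge n+2$ prime to $p$, and adjoin all the $(1+T^{m_n})^{1/p^n}$ to $C(T)$. This abelian extension has infinitely many branch points. Its differents are unbounded at the Gauss point, but it splits over $|T|<|p|$.
\end{enumerate}
\end{rem}

\section{Appendix (Criteria and examples)}\label{sec:app}
\begin{proof}[Proof of Corollary~\ref{cor:main}]
In cases (i) and (ii) we show that the tower is deep. Both hypotheses are preserved by the covering of Remark~\ref{rem:genus}, so there we may assume $g_X\ge2$.

(i) Let $z\in S$ be the given point. Let $D$ be the component of $X\setminus\Gamma_X$ containing it, with boundary point $a$. Choose $\infty\notin D$ and $\partial$ of the form $(t+\cdots)\,d/dt$, where $t$ is a local coordinate at $z$. Let $y\in Y$ lie over $z$, with ramification index $e$. The component of $Y\setminus\Gamma_Y$ containing $y$ maps into $D$. For a coordinate $T$ on this unit disc centered at $y$, we have $\partial T=T/e+\cdots$ and $\log|\partial T|=\psi_Y\le\psi_Y(a)$. Hence $\psi_Y(a)\ge v_p(e)$, and the tower is deep by (\ref{eq:basic}).

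(ii) Suppose that the tower is not deep. This is unaffected by extension of $C$, by (\ref{eq:basic}) at a vertex of $\Gamma_X$. So we may assume that $C$ is spherically complete with value group $\mathbb{R}_{>0}$. Then all points have type $1$ or $2$. Every point has an affinoid neighborhood on which some choice of $\partial$ has no zero or pole. As $\delta_Y\le\psi_Y-\psi_X$, Lemma~\ref{lem:shallow}(i) and compactness give an integer $c$ with $\delta_Y\le c$ for all $Y$ and at all points of type $2$.

Consider a central extension of $\Delta=\mathrm{Gal}(Y/X)$ by $\mu_{p^n}$, and fix $z_0\in X(C)$. On the affine curve $X\setminus\{z_0\}$, the $\Delta$-torsor $Y$ lifts to this extension. The lift is obtained by adjoining $h^{1/p^n}$ for some $h\in C(Y)^\times$. By centrality, $\gamma h/h$ is a $p^n$-th power for all $\gamma\in\Delta$. Moreover $\mathrm{div}\,h\equiv kf^*(z_0)\bmod p^n$ for some integer $k$. The class of the extension in $\coh^2_{\text{\'et}}(X,\mu_{p^n})=\mathbb{Z}/p^n$ is the obstruction to lifting over all of $X$. It is given by the local monodromy at $z_0$, so it equals $\pm k$.

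By Lemma~\ref{lem:norm}(ii) at points of type $2$, and by \'etaleness at points of type $1$, we can cover $X$ by opens $U$ admitting $a_U\in\OO(f^{-1}U)$ with $\mathrm{Tr}(a_U)=1$ and $|a_U|\le p^{c+1}$. After refining the covering, choose $h_U\in h\,C(Y)^{\times p^n}$ whose divisor over $U$ is $kf^*(z_0)$. Put $\omega_U=\mathrm{Tr}(a_U\,dh_U/h_U)$. This form is holomorphic on $U$, except for a simple pole of residue $k$ at $z_0$ if $z_0\in U$. The form
\[
f^*\omega_U-d\log h=\sum_{\gamma\in\Delta}\gamma(a_U)\,d\log(\gamma h_U/h)
\]
has K\"ahler norm $\le p^{c+1-n}$. Hence the holomorphic cocycle $(\omega_U-\omega_{U'})$ has norm $\le p^{2c+1-n}$ on $X$.

The class of this cocycle in $\coh^1(X,\Omega^1)=C$ is $\pm k$. On the other hand, take a semistable model $\mathfrak X$ adapted to a finite affinoid refinement of the covering. As in the proof of Lemma~\ref{lem:cousin}, the cocycle has values in $p^{n-2c-1}\omega_{\mathfrak X}$. Since $\coh^1(\mathfrak X,\omega_{\mathfrak X})=\OO_C$, we get $v_p(k)\ge n-2c-1$. So all the images in (ii) have order $\le p^{2c+1}$, contrary to the hypothesis.

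(iii) If $\tX$ is not perfectoid, the $G$-torsor is trivial near every point of $X(C)\setminus S$, by Theorem~\ref{thm:main}. The Sen map is a morphism of pro-\'etale vector bundles which is functorial in the torsor \cite[\S3.3]{RC}. So it vanishes over all these points. The classical points are dense in every affinoid, hence it vanishes identically.
\end{proof}

\begin{rem}\label{rem:ex}
We end with examples of perfectoid towers.
\begin{enumerate}
\item Corollary~\ref{cor:main}(i) applies to any descending chain of normal subgroups of finite index in $\mathrm{PSL}_2(\mathbb{Z})$, congruence or not, whose cusp widths have unbounded $p$-part.
\item Let $\varphi\in C[T]$ be a post-critically finite polynomial of positive degree divisible by $p$. Let $L$ be the splitting field over $C(t)$ of all the $\varphi^{\circ n}(T)-t$. It has finitely many branch points, and the ramification index at infinity in level $n$ is $(\deg\varphi)^n$. So this tower is perfectoid.
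\item Choose primes $\ell_n\equiv1\bmod 2p^n$ and put $G=\prod_{n\ge2}\mathrm{PSL}_{p^n}(\mathbb{F}_{\ell_n})$. Suitably scaled clock and shift matrices $A_n,B_n\in\mathrm{SL}_{p^n}(\mathbb{F}_{\ell_n})$ have a central commutator of order $p^n$. Let $X$ be any curve of genus $3$, and let $a_i,b_i$ be standard generators of its fundamental group. In the $n$-th factor, send $(a_1,b_1)$ to $(A_n,B_n)$, send $a_2,a_3$ to two generators, and send $b_2,b_3$ to $1$. The factors are non-isomorphic simple groups, so this defines a surjection onto $G$. The extension $\mathrm{SL}_{p^n}(\mathbb{F}_{\ell_n})$ gives a class of order $p^n$ on $X$. By Corollary~\ref{cor:main}(ii), this \'etale tower is perfectoid, although no open subgroup of $G$ has an infinite $p$-adic Lie quotient.
\end{enumerate}
\end{rem}

\end{document}
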